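\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[The sharp modulus of continuity of maximal operators]{The sharp modulus of continuity of maximal operators of convolution type at the derivative level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u^*$ be the maximal function associated to the heat kernel, the Poisson kernel or a fractional Poisson kernel. We prove that $u\mapsto\nabla u^*$ is bounded and continuous from $W^{1,1}(\R^d)$ to $L^1(\R^d)$ in every dimension. We also determine, up to constants, the modulus of continuity of this map on bounded sets of functions whose gradients have a prescribed $L^1$ modulus of continuity. When the latter is $h^\sigma$, with $0\le\sigma\le1$, the answer is $(\varepsilon\log\frac1\varepsilon)^{\sigma/(1+\sigma)}$.
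\end{abstract}

\maketitle

\section{Introduction}

\subsection{A brief historical background}
Kinnunen \cite{Ki} showed that the centered Hardy--Littlewood maximal operator $M$ is bounded on $W^{1,p}(\R^d)$ for $p>1$. Haj\l asz and Onninen \cite{HO} asked whether $f\mapsto\nabla Mf$ is bounded from $W^{1,1}(\R^d)$ to $L^1(\R^d)$. On the line this was settled by Kurka \cite{Ku}, after the results of Tanaka \cite{Ta} and of Aldaz and P\'erez L\'azaro \cite{AP} for the uncentered operator. Recent preprints of OpenAI \cite{OAI} and Long \cite{Lo} give a positive answer for $d=2$ and for all $d\ge2$, respectively.

These maps are not sublinear, so their continuity is a separate problem. For $p>1$ it was solved by Luiro \cite{Lu}. At $p=1$, Carneiro, Madrid and Pierce \cite{CMP} treated the uncentered operator on the line; see \cite{GK,CGM,BGMW} for the $BV$, radial and fractional versions. The first centered result is due to Gonz\'alez-Riquelme \cite{GR1} and is recalled below. Endpoint continuity for $M$ was then obtained in \cite{GR2} for $d=1$ and in \cite{Lo} for $d\ge2$. All these continuity theorems are qualitative.

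\subsection{Maximal operators of convolution type}
Throughout the paper $\phi$ is one of the probability densities
\begin{equation}\label{kernels}
\phi(x)=\pi^{-d/2}e^{-|x|^2}\qquad\text{or}\qquad\phi(x)=c_{d,s}(1+|x|^2)^{-(d+s)/2},\quad s>0.
\end{equation}
The first is the heat kernel. The second is the Poisson kernel if $s=1$, and the fractional Poisson kernel of Caffarelli and Silvestre \cite{CaSi} with parameter $\alpha$ if $s=1-\alpha$. We put $\phi_t(x)=t^{-d}\phi(x/t)$ and
$$\tilde u(x,t)=|u|*\phi_t(x),\qquad u^*(x)=\sup_{t>0}\tilde u(x,t).$$

For the heat and Poisson kernels, Carneiro and Svaiter \cite{CS} found that $u^*$ is subharmonic where $u^*>|u|$, and deduced the endpoint gradient bound on the line; see also \cite{CFS}. Radial data in higher dimensions were handled in \cite{CG}. The main theorem of \cite{GR1} says that $u\mapsto(u^*)'$ is continuous from $W^{1,1}(\R)$ to $L^1(\R)$ for the heat kernel and for $0<s\le1$. In higher dimensions, the endpoint bound for general radial kernels is asked for by Carneiro and Weigt \cite{CW}. The continuity theorem of \cite{Lo} concerns compactly supported kernels and does not cover \eqref{kernels}.

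Our first result extends the theorem of \cite{GR1} to all dimensions and makes it quantitative. Write
$$\|u\|_{1,1}=\|u\|_1+\|\nabla u\|_1,\qquad\omega_u(h)=\sup_{|y|\le h}\|\nabla u(\cdot+y)-\nabla u\|_1.$$
All constants, including those implicit in $\lesssim$ and $\asymp$, depend only on $d$ and $\phi$.

\begin{theorem}\label{main}
Let $d\ge1$ and $u\in W^{1,1}(\R^d)$. Then $u^*\in W^{1,1}_{\rm loc}(\R^d)$ and $\|\nabla u^*\|_1\lesssim\|\nabla u\|_1$. If $\|u-v\|_{1,1}\le\varepsilon$, then for every $0<h\le1$
\begin{equation}\label{stability}
\|\nabla u^*-\nabla v^*\|_1\lesssim\frac{\varepsilon}{h}\log\Big(2+\frac{\|u\|_1}{\varepsilon}\Big)+\omega_u(h)+h\|\nabla u\|_1.
\end{equation}
In particular, $u\mapsto\nabla u^*$ is continuous from $W^{1,1}(\R^d)$ to $L^1(\R^d)$.
\end{theorem}

This estimate is optimal, logarithm included, whatever the size of $\omega_u$. Call $\omega:(0,1]\to(0,1]$ \emph{admissible} if $\omega$ is nondecreasing, $\omega(h)/h$ is nonincreasing and $\omega(1)=1$. Define
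\begin{align*}
\mathcal K_\omega&=\{u:\ \|u\|_{1,1}\le1,\ \omega_u\le\omega\text{ on }(0,1]\},\\
\Omega_\omega(\varepsilon)&=\sup\{\|\nabla u^*-\nabla v^*\|_1:\ u\in\mathcal K_\omega,\ \|u-v\|_{1,1}\le\varepsilon\}.
\end{align*}

\begin{theorem}\label{sharp}
Let $d\ge1$. There is $\varepsilon_0=\varepsilon_0(d,\phi)>0$ such that, for every admissible $\omega$ and $0<\varepsilon<\varepsilon_0$,
$$\Omega_\omega(\varepsilon)\asymp\omega(h_\varepsilon),\qquad\text{where}\quad h_\varepsilon\,\omega(h_\varepsilon)=\varepsilon\log\tfrac1\varepsilon.$$
The lower bound is realized by smooth nonnegative functions $u,v\in\mathcal K_\omega$.
\end{theorem}

For $\omega(h)=h^\sigma$ we get $(\varepsilon\log\frac1\varepsilon)^{\sigma/(1+\sigma)}$. Taking $\sigma=0$, the map is not uniformly continuous on the unit ball of $W^{1,1}$. Taking $\sigma=1$, it misses H\"older continuity of order $1/2$ on the unit ball of $W^{2,1}$ by exactly a factor $(\log\frac1\varepsilon)^{1/2}$. To our knowledge, \eqref{stability} and Theorem \ref{sharp} are new also for $d=1$.

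The proof in \cite{GR1} rests on a local bound that survives linear perturbations. We prove a local bound in $\R^d$ that survives a different perturbation at each time $t$ (Proposition \ref{perturbed}). We need this freedom because the tails of the Poisson kernels produce large terms depending on $t$. The proof splits a gradient into a part with a locally coherent direction and errors of mean zero, a principle that also underlies \cite{OAI,Lo}. It uses as well the classical devices of stopping times and random dyadic grids. Combining this bound at small times with subharmonicity at large times, we show that $u^*$ inherits from $u$ a form of smoothness between orders one and two (Proposition \ref{smoothness}). Interpolation with an $L^1$ estimate (Lemma \ref{layers}) then gives \eqref{stability}.

\section{Preliminaries}

For the heat kernel we set $s=1$. Let $\psi(x)=(1+|x|)^{-d-s}$. We use freely that $\phi$ is positive and radially decreasing, that $\psi*\psi\lesssim\psi$, that $|f|*\psi_t\lesssim Mf$, and that
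\begin{equation}\label{tails}
|D^i\phi(x)|\lesssim(1+|x|)^{-i}\psi(x)\quad(i=0,1,2),\qquad\phi_t(x)\lesssim(t/r)^s\phi_r(x)\quad(t\le r\le|x|).
\end{equation}
We write $d_*=1+1/d$, so that $W^{1,1}\subset L^{d_*}$ and $M$ is bounded on $L^{d_*}$. The total variation of a measure is denoted by $\|\cdot\|$.

Fix a smooth radial $\eta\ge0$ of integral one, supported in the unit ball. By Newton's theorem $\delta_0-\eta=\Delta N$ for some $N\in W^{1,1}$ supported in the unit ball. The field $\Gamma=\nabla N$ satisfies $|\Gamma(x)|\lesssim|x|^{1-d}$ and $|\nabla\Gamma(x)|\lesssim|x|^{-d}$ for $x\ne0$.

Let $Y$ be the space of functions $a$ such that $\int_{B(0,R)}|a|=o(R)$ as $R\to\infty$ and $\Delta a$ is a finite measure. We measure smoothness with the seminorms
$$[G]_h=\inf\big\{h\|\Delta a\|+\|\nabla b\|_1+h^{-1}\|b\|_1:\ G=a+b,\ a\in Y,\ b\in W^{1,1}\big\},\qquad h>0.$$
Since $[G(h\,\cdot)]_1=h^{1-d}[G]_h$, statements about them reduce to $h=1$.

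\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item[(i)] If $\int_{B(0,R)}|a|=o(R)$ and $\Delta a\ge-\sigma$ for a finite measure $\sigma\ge0$, then $a\in Y$ and $\|\Delta a\|\le2\|\sigma\|$. In particular, $\|\Delta|a|\|\le2\|\Delta a\|$ for $a\in Y$.
\item[(ii)] $\|G-G*\eta\|_{1,1}+\|\Delta(G*\eta)\|_1\lesssim[G]_1$.
\item[(iii)] $\|\nabla G\|_1\lesssim h^{-1}\|G\|_1+[G]_h$.
\item[(iv)] $[u]_h\lesssim\omega_u(h)$ for $u\in W^{1,1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Testing the positive measure $\Delta a+\sigma$ with cutoffs at scale $R\to\infty$ shows that its mass is at most $\|\sigma\|$. Together with Kato's inequality $\Delta|a|\ge-|\Delta a|$, this gives (i). Items (ii) and (iii) follow from the identities $a-a*\eta=\Delta a*N$ and $\nabla a=a*\nabla\eta+\Delta a*\Gamma$.

For (iv), take $h=1$, $a=u*\eta$ and $b=u-a$. Since $\int\nabla\eta=0$, we have $\|\Delta a\|_1+\|\nabla b\|_1\lesssim\omega_u(1)$. Since $\eta$ is even, $\|b\|_1\le\sup_{|y|\le1}\|u(\cdot+y)+u(\cdot-y)-2u\|_1\lesssim\omega_u(1)$.
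\end{proof}

\begin{lemma}\label{lattice}
We have $[\,|G|\,]_h\lesssim[G]_h$. Consequently $[\max\{G_1,G_2\}]_h\lesssim[G_1]_h+[G_2]_h$.
\end{lemma}

\begin{proof}
Let $h=1$, $a=G*\eta$, $b=G-a$, $W=|a|$ and $\sigma=|\Delta W|$. Then $\|\sigma\|+\|b\|_{1,1}\lesssim[G]_1$. Almost everywhere
$$\big||G|-W\big|\le|b|,\qquad\big|\nabla|G|-\nabla W\big|\le|\nabla b|+2|\nabla W|\one_{\{0<W\le|b|\}},$$
so only the last term has to be estimated.

Given a cube $R$ of side $\ell$ and $\lambda>0$, take a smooth $\xi$ with $\lambda\one_R\le\xi\le\lambda\one_{2R}$ and $|\nabla\xi|\lesssim\lambda/\ell$. Testing $\Delta W$ with $(\xi-W)_+$ gives
$$\int_{\{W<\xi\}}|\nabla W|^2\le\int_{\{W<\xi\}}|\nabla W||\nabla\xi|+\lambda\sigma(2R).$$
The left side is therefore $O(\lambda^2\ell^{d-2}+\lambda\sigma(2R))$, and by Cauchy--Schwarz
\begin{equation}\label{cacc}
\int_{R\cap\{W<\lambda\}}|\nabla W|\lesssim\lambda\ell^{d-1}+\ell\,\sigma(2R).
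\end{equation}

We now follow the usual proof of Gustin's boxing inequality \cite{Gu}. By the coarea formula there are $\lambda_j\in(2^{j-1},2^j)$, $j\in\mathbb Z$, such that the sets $E_j=\{|b|>\lambda_j\}$ satisfy $\sum_j2^j(|E_j|+\operatorname{Per}E_j)\lesssim\|b\|_{1,1}$. Let $\mathcal R_j$ consist of the maximal dyadic cubes of side at most $1$ in which $E_j$ has density greater than $2^{-d-1}$. These cubes cover almost all of $E_j$, and in those of side less than $1$ the density is at most $1/2$. The relative isoperimetric inequality gives $\sum_{R\in\mathcal R_j}\ell(R)^{d-1}\lesssim|E_j|+\operatorname{Per}E_j$.

Apply \eqref{cacc} once to each $R\in\bigcup_j\mathcal R_j$, with $\lambda=2^{j+1}$ for the largest $j$ such that $R\in\mathcal R_j$. The sum of $\ell(R)\sigma(2R)$ over all dyadic cubes of side at most $1$ is $O(\|\sigma\|)$. Hence $\int_{\{0<W\le|b|\}}|\nabla W|\lesssim\|b\|_{1,1}+\|\sigma\|$.
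\end{proof}

Until the last step of Section \ref{proofmain}, \emph{$u$ and $v$ are Lipschitz and compactly supported}. Their maximal functions are then Lipschitz. Put
$$U_ru=\sup_{t\ge r}\tilde u(\cdot,t).$$
The next lemma is a version of the subharmonicity property of \cite{CS,GR1}.

\begin{lemma}\label{large}
We have $U_ru\in Y$ and $\|\Delta U_ru\|\le2\|\Delta\tilde u(\cdot,r)\|_1\lesssim r^{-1}\|\nabla u\|_1$.
\end{lemma}

\begin{proof}
The function $U=U_ru$ is $O(|x|^{-d})$ at infinity. It is semiconvex, because the Hessians of $\tilde u(\cdot,t)$, $t\ge r$, are uniformly bounded. So the singular part of $\Delta U$ is nonnegative and, by Alexandrov's theorem, the density of the remaining part is the pointwise Laplacian.

Let $U$ be twice differentiable at $x$, and let $U(x)=\tilde u(x,t)$ with $t\ge r$. Then $\Delta U(x)\ge\Delta_x\tilde u(x,t)$. If $t>r$, then $\tilde u_t=0$ and $\tilde u_{tt}\le0$ at $(x,t)$. According to the kernel,
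$$\Delta_x\tilde u=\frac2t\tilde u_t\qquad\text{or}\qquad\Delta_x\tilde u+\tilde u_{tt}+\frac{1-s}t\tilde u_t=0,$$
so $\Delta_x\tilde u(x,t)\ge0$ in that case. Thus $\Delta U\ge-|\Delta\tilde u(\cdot,r)|$, and Lemma \ref{basic}(i) applies.
\end{proof}

In general $u^*-v^*$ is not integrable. We therefore write $u^*=\sum_{k\ge0}S_ku$, where
$$S_0u=u^*-U_1u,\qquad S_ku=U_{2^{k-1}}u-U_{2^k}u\quad(k\ge1).$$
The series converges uniformly.

\begin{lemma}\label{layers}
If $\|u-v\|_{1,1}\le\varepsilon$, then $\|S_ku-S_kv\|_1\lesssim\varepsilon\log(2+\|u\|_1/\varepsilon)$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Let $w=|u-v|$ and $f=\min\{|u|,|v|\}$. It suffices to compare $S_kf$ with $S_kg$ for $g\in\{|u|,|v|\}$; note that $f\le g\le f+w$. If $k\ge1$, we first make a dilation that preserves $L^1$ norms and sends the scale $2^k$ to $1$. The operator $S_k$ then takes the form $f\mapsto(Af-Uf)_+$. Here $U=U_1$ and $Af=\sup_{t\in J}f*\phi_t$, with $J=(0,1]$ if $k=0$ and $J=[\frac12,1]$ otherwise. We have
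$$|(Ag-Ug)_+-(Af-Uf)_+|\le Aw+\min\{(Af-Uf)_+,Uw\}.$$
On a ball $B=B(y,1)$,
\begin{equation}\label{localA}
Aw\lesssim M(w\one_{2B})+w*\psi(y).
\end{equation}
Using the Sobolev inequality on $2B$ and integrating in $y$, we get $\|Aw\|_1\lesssim\|w\|_{1,1}$ for $k=0$. For $k\ge1$ we simply have $Aw\lesssim w*\psi$. In both cases $\|Aw\|_1\lesssim\varepsilon$.

For the other term we may assume $f,w\not\equiv0$. Let $\mathcal Mf(y)=\sup_{r\ge1}r^{-d}\int_{B(y,r)}f$. Then $Uf\asymp\mathcal Mf(y)\asymp\sup_{r\ge1}f*\psi_r(y)$ on $B$, and likewise for $w$. By \eqref{localA} for $f$, $|B\cap\{Af>\lambda\}|\lesssim f*\psi(y)/\lambda$. Hence
\begin{align*}
\int_B\min\{(Af-Uf)_+,Uw\}&\le\int_0^{C\mathcal Mw(y)}|B\cap\{Af>c\mathcal Mf(y)+\lambda\}|\dd\lambda\\
&\lesssim f*\psi(y)\,\log\Big(1+\frac{\mathcal Mw(y)}{\mathcal Mf(y)}\Big).
\end{align*}
Let $\sigma$ be the measure with density $f*\psi$. If $\mathcal Mw(y)>\lambda\mathcal Mf(y)$, then for some $r\ge1$
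$$\int_{B(y,r)}w>\lambda r^d\mathcal Mf(y)\gtrsim\lambda\,\sigma(B(y,3r)).$$
Vitali's covering lemma gives $\sigma\{\mathcal Mw>\lambda\mathcal Mf\}\lesssim\varepsilon/\lambda$. Integrating in $y$, we conclude that
$$\int_{\R^d}\min\{(Af-Uf)_+,Uw\}\lesssim\int_0^\infty\min\Big\{\|u\|_1,\frac\varepsilon\lambda\Big\}\frac{\dd\lambda}{1+\lambda}\lesssim\varepsilon\log\Big(2+\frac{\|u\|_1}\varepsilon\Big).$$
\end{proof}

\section{Novel tools}

Most of this section is devoted to the following local bound. The function $f$ may change sign, and nothing is assumed about the size of $c_t$ or its dependence on $t$.

\begin{proposition}\label{perturbed}
Let $B$ be a ball of radius $1$, let $f\in W^{1,1}(\R^d)$ be supported in $2B$, and let $\mathcal I\subset(0,1]$ be finite. For $t\in\mathcal I$, let $c_t$ be Lipschitz on $B$ with $|\nabla c_t|\le\gamma$ a.e. Then
$$\int_B\Big|\nabla\max_{t\in\mathcal I}(f*\phi_t+c_t)\Big|\lesssim\mathsf A:=\|\nabla f\|_1+\|\gamma\|_{L^{d_*}(B)}.$$
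\end{proposition}

We take $B=B(0,1)$ and extend $c_t$ by inversion in $\partial B$ to the ball $20dB$, outside which it will never be evaluated. The extensions have a common gradient bound $\gamma_0$, which we set equal to zero off $20dB$, with $\|\gamma_0\|_{d_*}\lesssim\mathsf A$. Following Rubio de Francia, we replace $\gamma$ by $\sum_{i\ge0}(2\|M\|_{L^{d_*}\to L^{d_*}})^{-i}M^i\gamma_0$. From now on,
$$|\nabla c_t|\le\gamma\ \text{ on }20dB,\qquad M\gamma\lesssim\gamma,\qquad\|\gamma\|_{d_*}\lesssim\mathsf A.$$
Set $H_t=f*\phi_t+c_t$ and $g=\max_{t\in\mathcal I}H_t$. Let $\Lambda=100d$, let $n$ be the least integer with $2^n\ge4\Lambda$, and let $\Lambda_1=2^{n+1}$. Choose $j_0$ with $2^{j_0+n}<\min\mathcal I$. A \emph{generation} is an integer $j\in[j_0,2]$.

\subsection{Cancellation in the gradient}
A \emph{particle} $p$ has a position $z_p\in2B$, a mass $m_p>0$ and a unit direction $\nu_p$.

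\begin{lemma}\label{particles}
There is a finite family of particles, each alive during an interval of generations, with the following properties. Let $P_j$ be the set of particles alive in generation $j$, and let $\mu_j=\sum_{p\in P_j}m_p\nu_p\delta_{z_p}$.
\begin{enumerate}
\item[(i)] If $p,q\in P_j$ and $|z_p-z_q|\le2^{j+1}$, then $|\nu_p-\nu_q|\le1/8$.
\item[(ii)] $\nabla f-\mu_j=\sum_{i\le j}\int\nu(\delta_z-\delta_{z'})\dd\pi_i(z,z',\nu)$, where $\pi_i$ is a positive measure carried by the triples with $|z-z'|\le2^{i+1}$ and $|\nu|=1$.
\item[(iii)] $\sum_pm_p+\sum_i\|\pi_i\|\lesssim\|\nabla f\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $2B$ into finitely many sets of diameter at most $2^{j_0}$, and concentrate the integral of $\nabla f$ over each set at one of its points. This gives a first list of particles. The error has the form in (ii), with $i=j_0$ and mass $\|\nabla f\|_1$.

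For $j=j_0,j_0+1,\dots,2$ we update the list as follows. As long as some pair violates (i), take such a pair $p,q$ for which the smaller mass $m=m_p$ is as large as possible. Delete $p$, reduce $m_q$ by $m$, and create at $z_p$ a new particle carrying the vector $m(\nu_p+\nu_q)$. Zero vectors are omitted. This step does not increase the number of particles, and it changes the associated measure by $m\nu_q(\delta_{z_p}-\delta_{z_q})$. It lowers the total mass by at least $cm$, because $|\nu_p+\nu_q|^2\le4-1/64$. So the sum of $m$ over all steps of all generations is $O(\|\nabla f\|_1)$.

If the procedure does not stop in generation $j$, then $m\to0$ and we pass to the limit. We keep the finitely many particles that are never deleted and whose masses have a positive limit. The total mass of the others tends to zero. The survivors satisfy (i), since a violating pair among them would keep $m$ bounded below.

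While a particle is on the list, its position and direction are fixed and its mass does not increase. We may therefore split it into finitely many particles of constant mass, each alive during an interval of generations. Their total mass is at most $\|\nabla f\|_1+2\sum m$.
\end{proof}

Let $\tau_p=\max\{2^j:p\in P_j\}$. Two particles that are alive together remain so up to the scale $\min\{\tau_p,\tau_q\}$. Hence
\begin{equation}\label{parallel}
p,q\in P_j,\quad|z_p-z_q|\le2\min\{\tau_p,\tau_q\}\quad\Longrightarrow\quad|\nu_p-\nu_q|\le1/8.
\end{equation}

\subsection{Stopping balls}
Let $K$ be a large constant, to be fixed in Lemma \ref{monotone}. Define
$$w_j(z)=\sum_{p\in P_j}m_p\,\phi\Big(\frac{z-z_p}{\Lambda2^j}\Big)+\int_{B(z,\Lambda2^j)}\gamma.$$
Call $z$ \emph{heavy} in generation $j$ if $w_j(z)<K\sum_{p\in P_j,\,|z_p-z|<2^j}m_p$.

We select \emph{stopping balls} $T=B(z_T,r_T)$, with $r_T=2^{k_T}$. The \emph{core} of $T$ is $C_T=\{p\in P_{k_T}:z_p\in T\}$, and its weight is $w(T)=w_{k_T}(z_T)$. The first ball is $B(0,4)$. Then we take $j=1,0,\dots,j_0$ in this order. We select $B(z,2^j)$ as long as there is a point $z$, heavy in generation $j$, at distance greater than $\Lambda2^j$ from every particle of $P_j$ that belongs to a previously selected core.

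After the first ball, the cores are nonempty and pairwise disjoint. So the selection ends, and by Lemma \ref{particles}(iii)
\begin{equation}\label{packing}
\sum_Tw(T)\lesssim K\mathsf A.
\end{equation}
Note that the particles of $P_{k_T}$ located in $2\Lambda T$ have total mass $O(w(T))$. The construction also gives:
\begin{itemize}
\item[(H)] A point that is heavy in generation $j\le1$ lies within $\Lambda2^j$ of a particle of $C_T\cap P_j$, for some $T$ with $k_T\ge j$.
\item[(S)] If $T\ne T'$, $k_T\le k_{T'}$ and $q\in C_{T'}\cap P_{k_T}$, then $|z_q-z_T|>(\Lambda-2)r_T$. In particular, the balls $3dT$ of one generation are disjoint.
\end{itemize}
By Lemma \ref{particles}(i) we can choose $e_T$, in a fixed finite $\frac18$-net of the unit sphere, with $|e_T-\nu_q|\le1/4$ for all $q\in C_T$.

Given $x$ and $j$, put $D_p=|x-z_p|+2^j$. We call $p\in P_j$ \emph{negligible} at $(x,j)$ if one of the following holds:
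\begin{enumerate}
\item[(a)] $\tau_p\le\Lambda_1D_p$;
\item[(b)] for some $T$ with $k_T\ge j$ we have $p\in P_{k_T}$, $z_p\in2\Lambda T$ and $r_T\le\Lambda_1D_p$;
\item[(c)] for some $T$ with $k_T\ge j$, the distance $\delta$ from $z_p$ to the particles of $C_T\cap P_j$ satisfies $2^j\le\delta\le\min\{\tau_p,2r_T,\Lambda_1D_p\}$.
\end{enumerate}
The distance to an empty set is $\infty$. Let $\mathcal N_j(x)$ be the sum of $m_p\psi_{2^j}(x-z_p)$ over the particles negligible at $(x,j)$.

\begin{lemma}\label{negligible}
We have $\sum_j\|\mathcal N_j\|_1\lesssim K\mathsf A$.
\end{lemma}

\begin{proof}
For all $z$ and $\rho>0$,
\begin{equation}\label{geom}
\sum_{2^j\le\rho}\int_{\{\rho\le\Lambda_1(|x-z|+2^j)\}}\psi_{2^j}(x-z)\dd x\lesssim\sum_{2^j\le\rho}(2^j/\rho)^s\lesssim1.
\end{equation}
Taking $\rho=\tau_p$ and $\rho=r_T$, we see that (a) contributes $O(\sum_pm_p)$ and (b) contributes $O(\sum_Tw(T))$.

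In (c), fix $p$ and $T$. The set $C_T\cap P_j$ shrinks as $j\le k_T$ decreases, so $\delta$ can only grow. We apply \eqref{geom} with $\rho$ equal to the value of $\delta$ in the largest generation in which (c) occurs. This shows that the pair $(p,T)$ contributes $O(m_p)$.

If $\tau_p\ge r_T$, then $p\in P_{k_T}$ and $z_p\in3T$, so these pairs contribute $O(\sum_Tw(T))$. If $\tau_p<r_T$, then some $q\in C_T$ with $|z_p-z_q|\le\tau_p$ is alive at all scales from $\tau_p$ to $r_T$. For a given $p$ this happens for at most one $T$. Indeed, two such balls with $k_T\le k_{T'}$ would give $q'\in C_{T'}\cap P_{k_T}$ with $|z_{q'}-z_T|\le3r_T$, contrary to (S).
\end{proof}

We now show that, up to summable errors, $f*\phi_t$ increases in the direction $e_T$ until a smaller stopping ball is reached.

\begin{lemma}\label{monotone}
For a suitable $K=K(d,\phi)$ there are functions $\mathcal E_k\ge0$, with $\sum_k\|\mathcal E_k\|_1\lesssim\mathsf A$, having the following property. Let $t\in\mathcal I\cap(2^{k-1},2^k]$, let $k_T\ge k$ and let $x\in3dT$. Assume that $x\notin2T'$ whenever $k\le k_{T'}<k_T$. Then
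$$|\nabla f*\phi_t(x)|\le4\,e_T\cdot(\nabla f*\phi_t)(x)+\mathcal E_k(x)+C\gamma(x).$$
\end{lemma}

\begin{proof}
Until $K$ is chosen, the constants in this proof do not depend on it. We work in generation $j=k-n$ and write $r=2^j$. Thus $2\Lambda r\le t\lesssim r$ and $\phi_t\lesssim\psi_r$. Let $\rho$ be the smaller of $r_T$ and the distance from $x$ to the particles of $C_T\cap P_j$. Call $p\in P_j$ \emph{inner} if $\rho\ge4\Lambda r$ and $|x-z_p|<\rho/4$. Put
$$\Sigma=\sum_{p\in P_j}m_p\phi_t(x-z_p),\qquad\mathcal F_k=\sum_{k_{T'}\ge k}(2^k/r_{T'})^s\,r_{T'}^{-d}\,w(T')\one_{3dT'}.$$

\emph{Step 1: particles that are neither inner nor negligible.} For such a particle, $\rho\le4\Lambda D_p$ and $\tau_p>\Lambda_1D_p$.

Suppose that $|x-z_p|\ge r_T$. Then $p\in P_{k_T}$ and $|z_T-z_p|\le\Lambda|x-z_p|$. By \eqref{tails}, these particles contribute $O(\mathcal F_k(x))$ to $\Sigma$.

Suppose that $|x-z_p|<r_T$. Then $\rho<r_T$, since otherwise (b) would hold. So some $q\in C_T\cap P_j$ satisfies $|z_p-z_q|\le|x-z_p|+\rho\le\min\{\tau_p,2r_T\}$. As $\tau_q\ge r_T$, \eqref{parallel} gives $\nu_p\cdot e_T\ge1/2$.

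We also note that, if $\rho\ge4\Lambda r$, every particle considered in this step has $|x-z_p|>\rho/2$. Otherwise we are in the second case, and (c) holds with $\rho/2\le\delta\le3\rho/2$.

\emph{Step 2: an inner particle $p$ is negligible if $z_p$ is heavy in generation $j$.} By (H) there are $T'$ with $k_{T'}\ge j$ and $q\in C_{T'}\cap P_j$ such that $|z_p-z_q|\le\Lambda r$. Then $|x-z_q|<\rho/2$, so $T'\ne T$. If $k_{T'}\ge k_T$, then $q\in P_{k_T}$ and $z_q\in4dT$, contrary to (S). Hence either $k_{T'}<k$, or $x\notin2T'$ and therefore $r_{T'}\le|x-z_q|$. In both cases $r_{T'}\le\Lambda_1D_p$. So (a) holds if $\tau_p<r_{T'}$, and (b) holds otherwise.

\emph{Step 3: the remaining particles.} Let $X$ be the sum of $m_p\psi_r(x-z_p)$ over the inner particles that are not negligible, and suppose that there are some. Take a maximal $r$-separated set $Z$ of their positions. By Step 2 no point of $Z$ is heavy, so
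$$X\lesssim K^{-1}\sum_{z\in Z}\psi_r(x-z)w_j(z).$$
The part of this sum that involves $\gamma$ is $O(\gamma*\psi_r(x))=O(\gamma(x))$. For $q\in P_j$, the coefficient of $m_q$ is
$$\sum_{z\in Z}\psi_r(x-z)\,\phi\Big(\frac{z-z_q}{\Lambda r}\Big),$$
which is always $O(\psi_r(x-z_q))$. If $|x-z_q|>\rho/2$, then $|z-z_q|\ge|x-z_q|/2$ for all $z\in Z$. In that case the coefficient is also at most
$$Cr^{-d}\phi\Big(\frac{x-z_q}{2\Lambda r}\Big)\lesssim\phi_t(x-z_q).$$
If $|x-z_q|\le\rho/2$, then by Step 1 the particle $q$ is negligible or is counted in $X$. Therefore
$$X\lesssim K^{-1}\big(X+\mathcal N_j(x)+\Sigma+\gamma(x)\big).$$

\emph{Step 4: conclusion.} Let $\Sigma'$ be the part of $\Sigma$ coming from particles with $\nu_p\cdot e_T<1/2$. By Step 1, $\Sigma'\lesssim X+\mathcal N_j(x)+\mathcal F_k(x)$. By Step 3 we can fix $K$ so large that $\Sigma'\le\Sigma/6+C(\mathcal N_j+\mathcal F_k+\gamma)(x)$. Then $|\mu_j*\phi_t(x)|\le\Sigma$, while
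$$e_T\cdot(\mu_j*\phi_t)(x)\ge\tfrac12\Sigma-\tfrac32\Sigma'\ge\tfrac14\Sigma-C(\mathcal N_j+\mathcal F_k+\gamma)(x).$$
Finally, Lemma \ref{particles}(ii) and \eqref{tails} give
$$|(\nabla f-\mu_j)*\phi_t(x)|\lesssim\mathcal D_j(x):=\sum_{i\le j}2^{i-j}\int\psi_r(x-z)\dd\pi_i.$$
We take $\mathcal E_k=C(\mathcal N_{k-n}+\mathcal F_k+\mathcal D_{k-n})$. Its summability follows from Lemma \ref{negligible}, \eqref{packing} and Lemma \ref{particles}(iii).
\end{proof}

\subsection{Choice of a grid}
For $r=2^k\in[\min\mathcal I,4]$ let
$$\beta_k(x)=r^{-1}\sup\big\{|H_t(x)-H_t*\eta_r(y)|:\ t\in\mathcal I,\ t\le r,\ |y-x|\le dr\big\}.$$

\begin{lemma}\label{walls}
We have $\sum_{r_T\ge\min\mathcal I}\int_{3dT}\beta_{k_T}\lesssim\mathsf A$.
\end{lemma}

\begin{proof}
By the pointwise Poincar\'e inequality, $c_t$ contributes $O(M\gamma)=O(\gamma)$ to $\beta_k$. Moreover $\int_{3dT}\gamma\le w(T)$.

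For the contribution of $f$, rescale so that $r=1$. It is then at most
$$\sup_{t\le1}|\nabla f*\Gamma*\phi_t(x)|+d\sup_{t\le1,\ |y-x|\le d}|\nabla f*\eta*\phi_t(y)|,$$
which is sublinear in the measure $\nabla f$. Let $\Theta(x)=|x|^{1/2-d}$ for $|x|\le6d$, and $\Theta(x)=\phi(x/2)$ otherwise. Let $\Theta_0=\Theta\one_{B(0,3)}$. From $M\Theta_0(x)\lesssim|x|^{1/2-d}$ and \eqref{tails} we get $\sup_{t\le1}\Theta_0*\phi_t\lesssim\Theta$. We also have $|\Gamma|\lesssim\Theta_0$ and, for $|z-z'|\le2$,
$$|\Gamma(x-z)-\Gamma(x-z')|\lesssim|z-z'|^{1/2}\big(\Theta_0(x-z)+\Theta_0(x-z')\big).$$
The term with $\eta$ is easier, since $\eta$ is bounded, Lipschitz and supported in the unit ball. It follows that a unit point mass at $z$ contributes $O(\Theta(x-z))$, and that $\nu(\delta_z-\delta_{z'})$ contributes a function whose integral over $\R^d$ is $O(|z-z'|^{1/2})$.

Decompose $\nabla f$ by Lemma \ref{particles}(ii) with $j=k_T$. Since $\int_{3dT}\Theta(x-z)\dd x\lesssim\phi((z_T-z)/\Lambda)$, the measure $\mu_{k_T}$ contributes $O(w(T))$ to the integral over $3dT$. The balls $3dT$ of one generation are disjoint. Returning to the original scale, the whole sum is therefore
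$$\lesssim\sum_Tw(T)+\sum_k\sum_{i\le k}2^{(i-k)/2}\|\pi_i\|\lesssim\mathsf A.$$
\end{proof}

Translate the standard dyadic grid by a vector chosen uniformly in $[0,4)^d$. Let $\mathcal Q$ be the family of cubes $Q$ of this grid such that $\ell(Q)=r_T\ge\min\mathcal I$ and $Q\cap2T\ne\emptyset$ for some $T$. Then $\overline Q\subset3dT$, so $T$ is unique, and we set $e_Q=e_T$. With $y_Q$ the center of $Q$, put
$$H_{t,Q}=H_t*\eta_{\ell(Q)}(y_Q),\qquad J(Q)=\int_{\partial Q}\max_{t\in\mathcal I,\ t\le\ell(Q)}|H_t-H_{t,Q}|\dd\mathcal H^{d-1}.$$
The stopping balls do not depend on the grid. The average, over the translations, of surface measure on the faces of the cubes of side $r$ is $d/r$ times Lebesgue measure. By Lemma \ref{walls} and \eqref{packing} we can thus fix a translation for which
\begin{equation}\label{cost}
\sum_{Q\in\mathcal Q}\Big(J(Q)+\int_Q\gamma\Big)\lesssim\mathsf A.
\end{equation}

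\subsection{Proof of Proposition \ref{perturbed}}
Let $\mathcal O$ be the union of the cubes of $\mathcal Q$ of side $4$. It contains $B(0,8)$, and hence every cube of $\mathcal Q$. For $x\in\mathcal O$ and $t\le1$, let $Q(x,t)$ be the smallest cube of $\mathcal Q$ that contains $x$ and has side at least $t$. This cube is the same for all $t\in(2^{k-1},2^k]$. For such $t\in\mathcal I$ and a.e. $x\in\mathcal O$, Lemma \ref{monotone} gives
\begin{equation}\label{cone}
|\nabla H_t(x)|\le4\,e_{Q(x,t)}\cdot\nabla H_t(x)+\mathcal E_k(x)+C_0\gamma(x).
\end{equation}
In what follows $t$ always ranges in $\mathcal I$.

\emph{Step 1: frozen maximal functions.} The \emph{children} of $Q\in\mathcal Q$ are the maximal cubes of $\mathcal Q$ strictly contained in $Q$. For $t\le\ell(Q)$ define
$$H_t^Q(x)=\begin{cases}H_{t,Q}&\text{if }x\notin Q,\\ H_{t,R}&\text{if $x$ lies in a child $R$ of $Q$ with }t\le\ell(R),\\ H_t(x)&\text{otherwise, that is, if }Q(x,t)=Q.\end{cases}$$
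Let $g_Q=\max_{t\le\ell(Q)}H_t^Q$ and $L_Q=\max_{t\le\ell(Q)}H_{t,Q}$. The function $g_Q$ is piecewise Lipschitz and equals $L_Q$ off $Q$.

At a point $x$ of a face, each one-sided limit of $H_t^Q$ is either $H_t(x)$ or $H_{t,R}$, where $R$ is $Q$ or a child of $Q$, $x\in\partial R$ and $t\le\ell(R)$. So the singular part of $Dg_Q$ has mass at most
$$J_Q=2J(Q)+2\sum_{R\text{ child of }Q}J(R).$$
Almost everywhere, the density $\nabla g_Q(x)$ is either zero or equal to $\nabla H_t(x)$ for some $t$ with $Q(x,t)=Q$. By \eqref{cone},
$$|\nabla g_Q|\le4\,e_Q\cdot\nabla g_Q+\sum_k\mathcal E_k\one_{\{Q(\cdot,2^k)=Q\}}+C_0\gamma\one_Q.$$
The measure $Dg_Q$ has integral zero, so $\int e_Q\cdot\nabla g_Q\le J_Q$. Summing over $Q$ and using \eqref{cost}, we obtain
\begin{equation}\label{frozen}
\sum_{Q\in\mathcal Q}\|Dg_Q\|\lesssim\mathsf A.
\end{equation}

\emph{Step 2: comparison with $g$.} For $x\in\mathcal O$, let $t(x)$ be the least $t$ with $g(x)=H_t(x)$. Let $Q_0=Q(x,t(x))$, and let $Q_1\supsetneq\dots\supsetneq Q_m$ be the smaller cubes of $\mathcal Q$ that contain $x$. With the conventions $L_{Q_{m+1}}=-\infty$ and $\ell(Q_{m+1})=0$,
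$$g_{Q_i}(x)=\max\Big\{L_{Q_{i+1}},\ \max_{\ell(Q_{i+1})<t\le\ell(Q_i)}H_t(x)\Big\}.$$
If $L_{Q_i}\le g(x)$ for all $i\ge1$, then $g(x)=g_{Q_0}(x)$. Since $\nabla g=\nabla g_Q$ a.e. on $\{g=g_Q\}$, \eqref{frozen} bounds the integral of $|\nabla g|$ over these points.

At any other point, let $R(x)=Q_i$ for the largest $i\ge1$ with $L_{Q_i}>g(x)$. Then
\begin{equation}\label{hole}
x\in R(x),\qquad\ell(R(x))<t(x),\qquad g_{R(x)}(x)\le g(x)<L_{R(x)}.
\end{equation}
Fix $e$ in the finite net, and let $E$ be the set of these remaining points for which $e_{Q(x,t(x))}=e$. By \eqref{cone}, it is enough to show that $\int_E(\partial_eg)_+\lesssim\mathsf A$.

\emph{Step 3: counting crossings.} Restrict everything to a generic line with direction $e$. On this line let $\Phi$ be a primitive of $C_0\gamma$, and put
$$G=g+\Phi,\qquad G_k=\max_{2^{k-1}<t\le2^k}H_t+\Phi,\qquad V_k=\{x:e_{Q(x,2^k)}=e\}.$$
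Here $k$ ranges over the indices for which the maximum is nonempty. We have $G_k\le G$, and $G_k'\ge-\mathcal E_k$ a.e. on $V_k$ by \eqref{cone}. By \eqref{hole}, the values $G(x)$ with $x\in E$ and $R(x)=R$ lie in an interval $I_R$ such that
$$|I_R|\le\operatorname{Var}g_R+C_0\int_R\gamma,$$
where the variation and the integral are taken along the line.

For a.e. level $\lambda$, each set $\{G_k=\lambda\}$ is finite, and $G_k'$ exists and is nonzero at each of its points. The same holds for $G$. Fix such a $\lambda$, and let $x_1<\dots<x_N$ be the points of $E$ where $G=\lambda$ and $G'>0$. For each $R$, discard the last $x_i$ with $R(x_i)=R$. This removes at most $\sum_R\one_{I_R}(\lambda)$ points.

If $x_i$ is not discarded, then $[x_i,x_{i+1}]\subset R(x_i)$. Let $t(x_i)\in(2^{k-1},2^k]$. Since $\ell(R(x_i))<2^k$, the cube $Q(\cdot,2^k)$ is constant on $R(x_i)$, so $[x_i,x_{i+1}]\subset V_k$. Moreover $G_k(x_i)=\lambda$, $G_k'(x_i)=G'(x_i)>0$ and $G_k(x_{i+1})\le\lambda$. Thus $(x_i,x_{i+1}]$ contains a point where $G_k=\lambda$ and $G_k'<0$. These intervals are disjoint, so
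$$N\le\sum_R\one_{I_R}(\lambda)+\sum_k\#\{y\in V_k:\ G_k(y)=\lambda,\ G_k'(y)<0\}.$$
We integrate in $\lambda$ and use the area formula. Along the line this gives
$$\int_E(g')_+\le\int_E(G')_+\le\sum_R|I_R|+\sum_k\int\mathcal E_k.$$
Integration over all lines, together with \eqref{cost} and \eqref{frozen}, finishes the proof. \qed

\subsection{Smoothness of the maximal function}

\begin{proposition}\label{smoothness}
For every $h>0$ we have $[u^*]_h\lesssim[u]_h$.
\end{proposition}

\begin{proof}
By scaling and Lemma \ref{lattice} we may assume $h=1$ and $u\ge0$. Put
$$a_0=u*\eta,\qquad a=a_0*\eta,\qquad b=u-a,\qquad\kappa=a*\phi-a,$$
$$F=\big(|\Delta a_0|+|b|+|\nabla b|+\big|\Delta|\kappa|\big|\big)*\psi.$$
Lemma \ref{basic} gives $\|F\|_1\lesssim[u]_1$. We have $F(x)\asymp F(y)$ if $|x-y|\lesssim1$, as well as $F*\psi\lesssim F$ and $|\Delta a|+|\nabla\Delta a|+|\Delta\kappa|\lesssim F$.

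By Lemma \ref{large}, $[U_1u]_1\lesssim\|\Delta a\|_1+\|b\|_1\lesssim[u]_1$. Also $[a+\kappa_+]_1\lesssim[u]_1$, by Lemma \ref{basic}(i). In view of Lemma \ref{lattice}, it suffices to prove that
$$Z=\sup_{0<t\le1}u*\phi_t-a-\kappa_+$$
satisfies $\|Z\|_{1,1}\lesssim\|F\|_1$. This follows by integrating in $y$ the estimate
\begin{equation}\label{localZ}
\int_B|Z|+|\nabla Z|\lesssim F(y),\qquad B=B(y,1),
\end{equation}
which we now prove.

\emph{Step 1: the smooth part.} For $0<t\le1$ let $\rho_t=\phi_t-t^s\phi-(1-t^s)\delta_0$, so that
$$Z=\sup_{0<t\le1}\big(b*\phi_t+a*\rho_t+t^s\kappa-\kappa_+\big).$$
The measure $\rho_t$ is radial, has integral zero and has total variation at most $2$. By \eqref{kernels}, its density is $O(|x|^{-d-s-2})$ for $|x|\ge1$, uniformly in $t$. The mean of $a$ over $\partial B(x,r)$ has derivative $\frac rd\fint_{B(x,r)}\Delta a$ with respect to $r$. Hence
$$a*\rho_t(x)=\int_0^\infty\frac rd\,\rho_t(\{|z|>r\})\Big(\fint_{B(x,r)}\Delta a\Big)\dd r.$$
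The same formula holds for $\nabla a$. Since $|\rho_t(\{|z|>r\})|\lesssim(1+r)^{-s-2}$, we get
\begin{equation}\label{remainder}
|a*\rho_t|+|\nabla a*\rho_t|\lesssim F+F*\psi\lesssim F.
\end{equation}

\emph{Step 2: the term $t^s\kappa$.} For $R\ge4$, the interior gradient estimate for the Laplacian and the formula for the derivative of spherical means give
\begin{align*}
\sup_{2B}|\nabla\kappa|&\le\frac CR\fint_{B(y,R)}|\kappa|+C_RF(y),\\
\fint_{B(y,R)}|\kappa|&\le\fint_{2B}|\kappa|+C_R\big|\Delta|\kappa|\big|(B(y,R))\le|\kappa(y)|+2\sup_{2B}|\nabla\kappa|+C_RF(y).
\end{align*}
Fixing $R$ large, we obtain $\sup_{2B}|\nabla\kappa|\le\frac1{10}|\kappa(y)|+C_1F(y)$.

If $|\kappa(y)|\le10C_1F(y)$, set $\theta=1$. Otherwise $\sup_{2B}|\nabla\kappa|\le|\kappa(y)|/5$, so $\kappa/\kappa(y)\in[\frac35,\frac75]$ on $2B$, and we set $\theta=\kappa(y)/\kappa$. In the second case $\theta(t^s\kappa-\kappa_+)$ is constant in $x$. In both cases, on $2B$,
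\begin{equation}\label{theta}
\theta\asymp1,\qquad|\nabla\theta|\lesssim1,\qquad\big|\nabla\big(\theta(t^s\kappa-\kappa_+)\big)\big|\lesssim F(y).
\end{equation}

\emph{Step 3: the local bound.} Let $\chi$ be a standard cutoff, equal to $1$ on $\frac32B$ and supported in $2B$. Let $f=\theta\chi b$. On $B$ we have $\theta Z=\sup_{t\le1}(f*\phi_t+c_t)$, where
$$c_t=\big[\theta\,((\chi b)*\phi_t)-f*\phi_t\big]+\theta\big[((1-\chi)b)*\phi_t+a*\rho_t\big]+\theta(t^s\kappa-\kappa_+).$$
The gradient of the first bracket at $x\in B$ is
$$\nabla\theta(x)\,(\chi b)*\phi_t(x)+\int(\theta(x)-\theta(z))\nabla\phi_t(x-z)\,(\chi b)(z)\dd z,$$
which is $O(M(\chi b)(x))$ by \eqref{tails}. The other two terms have gradient $O(F(y))$ on $B$, by \eqref{tails}, \eqref{remainder} and \eqref{theta}. So $|\nabla c_t|\le\gamma:=C(M(\chi b)+F(y))$. Since $\sup_{t\le1}(t^s\kappa-\kappa_+)=0$, we also have $|Z|\lesssim\gamma$ on $B$.

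By the Sobolev inequality, $\|\nabla f\|_1+\|\gamma\|_{L^{d_*}(B)}\lesssim F(y)$. Apply Proposition \ref{perturbed} to finite sets increasing to a dense subset of $(0,1]$. Lower semicontinuity of the variation gives $\int_B|\nabla(\theta Z)|\lesssim F(y)$, and \eqref{localZ} follows from \eqref{theta}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Let $u$ and $v$ be Lipschitz and compactly supported, with $\|u-v\|_{1,1}\le\varepsilon$. Write
$$\lambda=\varepsilon\log(2+\|u\|_1/\varepsilon),\qquad V=\|\nabla u\|_1+\varepsilon,\qquad W_k=S_ku-S_kv.$$
By Lemma \ref{layers}, $\|W_k\|_1\lesssim\lambda$. For $k\ge1$, Lemma \ref{large} gives $\|\Delta W_k\|\lesssim2^{-k}V$. Lemma \ref{basic}(iii), at the scale $2^{k/2}h$, then yields
$$\|\nabla W_k\|_1\lesssim2^{-k/2}\big(\lambda/h+hV\big).$$
For $k=0$ we use in addition Proposition \ref{smoothness}, Lemma \ref{basic}(iv) and the inequality $\omega_v\le\omega_u+2\varepsilon$:
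$$\|\nabla W_0\|_1\lesssim\lambda/h+[u^*]_h+[v^*]_h+hV\lesssim\lambda/h+\omega_u(h)+\varepsilon+hV.$$
Since $u^*-v^*=\sum_kW_k$ and $\varepsilon\lesssim\lambda/h$, summation gives \eqref{stability}.

Now let $u\in W^{1,1}$ be arbitrary, and take $u_i\in C_c^\infty$ converging to $u$ in $W^{1,1}$. Then $|u_i^*-u^*|\le M(u_i-u)\to0$ in $L^{d_*}$. By the case already proved,
$$\limsup_{i,j\to\infty}\|\nabla u_i^*-\nabla u_j^*\|_1\lesssim\omega_u(h)+h\|\nabla u\|_1,$$
and the right side tends to zero with $h$. So $u^*$ is weakly differentiable and $\nabla u_i^*\to\nabla u^*$ in $L^1$. Thus \eqref{stability} extends to all $u,v\in W^{1,1}$.

Letting $\varepsilon\to0$ and then $h\to0$ proves continuity. Finally, the choice $u=0$, $h=1$ gives $\|\nabla v^*\|_1\lesssim\|v\|_1+\|\nabla v\|_1$, and a dilation removes the term $\|v\|_1$. \qed

\section{Proof of Theorem \ref{sharp}}

Write $\ell=\log\frac1\varepsilon$ and $h=h_\varepsilon$. Since $r\le\omega(r)\le1$, the upper bound follows from \eqref{stability}. Also $h^2\le\varepsilon\ell$, so $h\le\varepsilon^{1/3}$ for small $\varepsilon$.

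For the lower bound we place small ripples on a plateau. They are visible in $u^*$, but the maximal function of one added bump covers them on about $\ell$ dyadic annuli.

Let $\beta=\frac12\min\{s,1\}$, $R=\varepsilon^{-1/d}$ and $\rho=\varepsilon^{-\vartheta}$. We take $\vartheta=\vartheta(d,s)>0$ so small that
\begin{equation}\label{small}
h^{\beta/2}+(\rho/R)^s+1/R=o(\rho^{-d})\qquad(\varepsilon\to0),
\end{equation}
uniformly in $\omega$. Fix a smooth $\chi$ with $\one_{B(0,1)}\le\chi\le\one_{B(0,2)}$. There is $c_0\in(0,1]$ such that $\chi*\phi_{|x|}(x)\ge3c_0|x|^{-d}$ for $|x|\ge4$. Define
$$\zeta(x)=|x|^{-d}\big(\chi(x/\rho)-\chi(x)\big),\qquad\xi(x)=\zeta(x)\sin(x_1/h),$$
$$u=\varepsilon\big(\chi(\cdot/R)+c_0\xi\big),\qquad v=u+\varepsilon\chi.$$
Both $u$ and $v$ are smooth and nonnegative. We have $\|D^i\xi\|_1\lesssim\ell h^{-i}$ for $i\le2$, and $\varepsilon\ell/h=\omega(h)\le1$. Hence $\|u\|_{1,1}+\|v\|_{1,1}\lesssim1$, $\|u-v\|_{1,1}\lesssim\varepsilon$, and
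$$\omega_u(r)+\omega_v(r)\lesssim r+\omega(h)\min\{1,r/h\}\lesssim\omega(r)\qquad(0<r\le1).$$
After multiplication by a small constant, $u$ and $v$ belong to $\mathcal K_\omega$ and are at distance at most $\varepsilon$. It remains to show that $\|\nabla u^*-\nabla v^*\|_1\gtrsim\varepsilon\ell/h$.

The function $\zeta$ is bounded and Lipschitz, uniformly in $\varepsilon$. Integration by parts in $x_1$ gives
\begin{equation}\label{parts}
|\xi*\phi_t|+t|\xi*\nabla\phi_t|\lesssim h+h/t.
\end{equation}
Since $\phi$ is even, convolution with $\phi_t$ multiplies $\sin(x_1/h)$ by a number in $[-1,1]$. Therefore
$$|\xi*\phi_t(x)|\le|\xi(x)|+\int|\zeta(x-z)-\zeta(x)|\phi_t(z)\dd z\le|\xi(x)|+Ct^\beta.$$
Using this for $t\le\sqrt h$ and \eqref{parts} for $t\ge\sqrt h$, we obtain from \eqref{small}
\begin{equation}\label{ripple}
\sup_{t>0}|\xi*\phi_t|\le|\xi|+o(\rho^{-d}).
\end{equation}

Let $\mathcal A=\{4<|x|<\rho\}$. At the points of $\mathcal A$ where $\sin(x_1/h)=1$ we have $u^*\ge u=\varepsilon(1+c_0|x|^{-d})$. Where $\sin(x_1/h)=0$, \eqref{ripple} gives $u^*\le\varepsilon(1+o(\rho^{-d}))$. Adding these oscillations along lines parallel to the first axis, we get
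$$\int_{\mathcal A}|\nabla u^*|\gtrsim\frac\varepsilon h\log\rho\gtrsim\frac{\varepsilon\ell}h.$$

On the other hand, for $x\in\mathcal A$ and small $\varepsilon$,
$$\tilde v(x,|x|)\ge\varepsilon\big(1-C(\rho/R)^s-Ch+3c_0|x|^{-d}\big)\ge\varepsilon\big(1+2c_0|x|^{-d}\big).$$
For $t\le1$, \eqref{tails} and \eqref{ripple} give $\tilde v(x,t)\le\varepsilon\big(1+(c_0+Ct^s+o(1))|x|^{-d}\big)$. So there is $t_0=t_0(d,\phi)>0$ such that $v^*=U_{t_0}v$ on $\mathcal A$. By \eqref{tails} and \eqref{parts},
$$|\nabla v^*(x)|\le\sup_{t\ge t_0}|\nabla_x\tilde v(x,t)|\lesssim\varepsilon\big(1/R+h+|x|^{-d-1}\big)\qquad\text{for a.e. }x\in\mathcal A.$$
Thus $\int_{\mathcal A}|\nabla v^*|\lesssim\varepsilon$ by \eqref{small}. Since $\ell/h\to\infty$, we conclude that
$$\|\nabla u^*-\nabla v^*\|_1\gtrsim\varepsilon\ell/h=\omega(h_\varepsilon).$$
\qed

\subsection{Concluding remarks}
The explicit form of the kernel matters in Lemma \ref{large} and in \eqref{remainder}. Proposition \ref{perturbed} needs only that $\phi$ is positive, radially decreasing and satisfies \eqref{tails}. Taking $c_t=0$ there and rescaling gives, for all such kernels, the variation bound with a kernel-dependent constant asked for in \cite{CW}. We have not tracked the dependence of the constants on $d$. Our argument does not give continuity on all of $BV(\R^d)$, since $\omega_u(h)$ does not tend to zero when $Du$ has a singular part.

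\end{document}
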